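# Complete boundary regularity for the anisotropic Plateau problem in codimension one

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a codimension-one integral current minimizing an elliptic anisotropic surface energy is regular near every point of a prescribed $C^{1,\alpha}$ boundary. This holds in every dimension, without convexity or density assumptions. The integrand may depend on position and need not be even. Potential energies, volume constraints and higher boundary multiplicity are allowed. This extends the theorems of Hardt–Simon and White from area to general elliptic integrands. In particular, every $C^{1,\alpha}$ Jordan curve in $\mathbb R^3$ bounds an embedded anisotropic minimizing surface of finite genus.

## 1. Introduction

### 1.1 Results

Let $n\ge3$ and let $U\subset\mathbb R^n$ be open. An *elliptic integrand* is a function $\Phi(x,\nu)$ which is positive and $C^3$ on $U\times(\mathbb R^n\setminus\{0\})$, is positively one-homogeneous in $\nu$, and has $D^2_\nu\Phi(x,\nu)$ positive definite on $\nu^\perp$.

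We identify an integer rectifiable $(n-1)$-current $T$ with a vector measure, namely multiplicity times unit normal times $\mathcal H^{n-1}$. The boundary of a set $F$ of finite perimeter is then $\mu_F=-D1_F$. We put
$$\mathbf\Phi(T;W)=\int_W\Phi\Big(x,\frac{dT}{d|T|}\Big)\,d|T|.$$

Let $g\in C^1(U)$. We call $T$ a *minimizer* for $(\Phi,g)$ if, for some $K\ge0$,
$$\mathbf\Phi(T;W)\le\mathbf\Phi(T-D\varphi;W)+\int g\varphi+K\Big(\int|\varphi|\Big)^2\tag{1.1}$$
for all open $W\Subset U$ and all $\varphi\in BV(U;\mathbb Z)$ with compact support in $W$. Solutions of the anisotropic Plateau problem satisfy (1.1) with $g=0$ and $K=0$. The function $g$ is a potential energy, and the last term accommodates volume constraints.

**Theorem 1.** *Let $\Gamma$ be an oriented, properly embedded $(n-2)$-dimensional submanifold of $U$ of class $C^{1,\alpha}$, $0<\alpha<1$. Let $T$ be a minimizer with $\partial T=[\![\Gamma]\!]$ in $U$. Then every $p\in\Gamma$ has a neighbourhood in which*
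$$T=[\![M]\!]+q[\![S]\!].$$
*Here $M$ is an oriented embedded $C^{1,\alpha}$ hypersurface with boundary $\Gamma$, of class $C^2$ away from $\Gamma$, and $q\ge0$ is an integer. If $q\geq1$, then $S$ is an embedded $C^2$ hypersurface without boundary which contains $M$ and has the same orientation.*

*If instead $\partial T=Q[\![\Gamma]\!]$ for an integer $Q\ge2$, then near $p$ the current $T$ is a sum, without cancellation, of $Q$ currents of this form.*

Points with $q=0$ are called *one-sided* and the others *two-sided*. Both kinds occur, for example for two concentric coplanar circles with the same orientation. Higher regularity of $M$ for smoother data follows from Schauder theory.

**Corollary 2.** *Let $\Phi=\Phi(\nu)$, and let $\Gamma\subset\mathbb R^n$ be as above and compact. Let $T$ minimize $\mathbf\Phi$ among integral currents with boundary $[\![\Gamma]\!]$.*

1. *The singular set of $T$ is a compact $\mathcal H^{n-3}$-null set disjoint from $\Gamma$.*
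2. *If $\Gamma$ is connected, all its points are one-sided.*
3. *If $n=3$ and $\Gamma$ is a Jordan curve, then $T$ is a compact, connected, oriented, embedded $C^{1,\alpha}$ surface with boundary $\Gamma$, taken with multiplicity one. In particular it has finite genus.*

**Corollary 3.** *Theorem 1 remains true if (1.1) is assumed only for those $\varphi$ with $\int\varphi=0$, with $K=0$.*

Corollary 3 covers an anisotropic capillary surface spanning a wire and enclosing a prescribed volume under gravity.

### 1.2 Previous results

For the area integrand, the case $Q=1$ is the theorem of Hardt and Simon [HS], and the case $Q\ge2$ is due to White [W]. Their work relies on Allard's boundary theory [A2] and on the monotonicity formula, which is not available for general integrands [A1].

The following was known for general elliptic integrands.

* The interior singular set is $\mathcal H^{n-3}$-null (Schoen, Simon and Almgren [SSA]). Interior singularities do occur in $\mathbb R^4$ (Morgan [M]).
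* Hardt [H] proved boundary regularity under a convexity assumption on the position of $\Gamma$. Boundary $\varepsilon$-regularity near a half-hyperplane of multiplicity one is in [H] and in Duzaar–Steffen [DS]. De Rosa and Resende [DR] prove a version for Lipschitz graphs.
* De Philippis and Maggi [DM] adapted Hardt's wedge argument to the free boundary problem of capillarity. They obtained regularity at almost every point of the contact line.
* The strongest previous result for general $\Gamma$ is in the preprint [FB] of September 2026: a flat blow-up exists at every boundary point, even for almost minimizers. This does not give regularity when the blow-up is two-sided, and full boundary regularity is stated as open in [FB, Remark 1.4].

Theorem 1 solves that problem. The main new point is regularity at two-sided points. This is needed even for a single Jordan curve, because one must know that the set of one-sided points is closed. Sections 4 and 5 overlap in their conclusions with [FB], but we do not use that paper.

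### 1.3 Idea of the proof

We lift $T$ to the boundary $\Sigma$ of a single set in the universal cover of the complement of $\Gamma$. On the cover, the angle $\theta$ around $\Gamma$ is a real-valued function. A barrier shows that $\theta$ is locally bounded on $\Sigma$. Its upper and lower limits at $p$ turn out to differ by $2\pi q$ with $q$ an integer.

The key observation is that the sheet carrying the *largest* angle projects *below* the sheet carrying the *smallest* angle. Any gap between the two projections therefore forces the oscillation of $\theta$ to drop at the next scale. The oscillation can never drop below $2\pi q$, so the gap at distance $r$ from $p$ is $O(r^{1+\beta})$. By a Hopf-type argument the gap must then vanish.

Several ingredients come from earlier work. The angle function and the use of Hopf's lemma to merge sheets appear in [HS]. Extremal wedges as a substitute for monotonicity come from [H] and [DM, Section 5]. The iteration in Lemma 6.2 is modelled on Krylov's boundary gradient estimate [K]. The reduction to $Q=1$ is White's [W].

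## 2. Interior theory

Write $R\preceq T$ if $R$ is an integer rectifiable current with $|T|=|R|+|T-R|$. In that case $\mathbf\Phi(T)=\mathbf\Phi(R)+\mathbf\Phi(T-R)$. Since $\mathbf\Phi$ is subadditive, **if $T$ is a minimizer and $R\preceq T$, then $R$ is a minimizer.**

In a ball where $\partial T=0$ we have $T=-Df$ with $f\in BV_{\rm loc}$ integer valued. Moreover
$$T=\sum_j\mu_{\{f>j\}},\qquad |T|=\sum_j|\mu_{\{f>j\}}|\tag{2.1}$$
(see [S, §27]). We call $F$ a *minimizing set* if $\mu_F$ is a minimizer. Thus the level sets in (2.1) are minimizing sets whenever $T$ is a minimizer.

Locally, a minimizing set is a $\Lambda$-minimizer in the sense of [DM]: a competitor $F'$ can lower $\mathbf\Phi$ by at most $\Lambda|F\Delta F'|$. We always take the open representative with $\partial F=\operatorname{spt}\mu_F$. We call a minimizer *autonomous* if $\Phi=\Phi(\nu)$, $g=0$ and $K=0$.

We use three standard facts. In the first two the integrand may vary, with uniform bounds on its ellipticity and its $C^3$ norm.

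**(I1) Density and compactness** [DM, Lemma 2.8 and Theorem 2.9]. A $\Lambda$-minimizer has perimeter at least $cr^{n-1}$ in small balls $B_r(x)$ with $x\in\partial F$. Let $F_i$ be $\Lambda_i$-minimizers, with $\Lambda_i\to0$ and with integrands converging to one independent of $x$. Then a subsequence converges in $L^1_{\rm loc}$ to an autonomous minimizing set $F$. The perimeter measures converge, and the boundaries converge locally in the Hausdorff sense.

**(I2) $\varepsilon$-regularity** [B, DS]. Suppose that in (I1) the limit $F$ coincides with a half-space near a compact part of the bounding hyperplane. Then, in a fixed neighbourhood of that part and for large $i$, the set $F_i$ is the subgraph of a function. These functions tend to zero in $C^{1,\gamma}$ for some $\gamma>0$.

**(I3) Singular set** [SSA]. Away from its boundary, an autonomous minimizer is regular outside a relatively closed $\mathcal H^{n-3}$-null set.

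The last term in (1.1) does not contribute to the first variation. So wherever the boundary of a minimizing set is $C^{1,\gamma}$, it is $C^2$, and its outer normal satisfies
$$\operatorname{tr}\big(D_\nu^2\Phi(x,\nu)D\nu\big)+b(x,\nu)=0,\qquad b=g+\sum_i\partial_{x_i}\partial_{\nu_i}\Phi.\tag{2.2}$$
For the subgraph of a function $u(x')$ this reads
$$A^{ij}(x',u,Du)\,\partial_{ij}u=B(x',u,Du).\tag{2.3}$$
Here $A$ and $B$ are $C^1$. For $|Du|\le1$ the matrix $A$ is uniformly elliptic and $|B|\le C|b|$. By the strong maximum principle, two ordered solutions which touch coincide.

**Lemma 2.1.** *Let $F$ be an autonomous minimizing set, $H$ an open half-space, and $x\in\partial F\cap\partial H$. If $F\subset H$ or $F\supset H$ near $x$, then $F=H$ near $x$.*

*Proof.* Complements minimize for the integrand $\Phi(-\nu)$, so we may assume $F\subset H$. We use [DM, Lemma 2.13]: an autonomous minimizing set contained in $H$, in a ball centred on $\partial H$, either has full trace on $\partial H$ or does not have the centre on its boundary.

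Thus $F$ has full trace near $x$. Hence $-\mu_{H\setminus F}=\mu_F-\mu_H\preceq\mu_F$, so $H\setminus F$ is minimizing for $\Phi(-\nu)$. It has zero trace, so by the same result it is empty near $x$. ∎

**Lemma 2.2.** *Let $F$ be an autonomous minimizing set in $\mathbb R^n$. Suppose $\partial F$ contains a nonempty relatively open subset of a hyperplane $P$. Then, in a neighbourhood of $P$, the set $F$ coincides with a half-space bounded by $P$.*

*Proof.* By (I3) the open subset contains a regular point, near which $F$ equals a half-space $H$ with $\partial H=P$. Let $Z$ be the set of points of $P$ near which $F=H$. It is open in $P$.

Near a regular point of $\partial F$ lying in $\overline Z$, the boundary is the graph over $P$ of a solution of $A^{ij}(Du)\partial_{ij}u=0$ which vanishes on an open set. The coefficients are Lipschitz, so $u\equiv0$ by unique continuation [AKS]. By (I3), $P\setminus\operatorname{Sing}\partial F$ is connected, so it equals $Z$.

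It follows that $\mu_H\preceq\mu_F$. Therefore $\mu_{F\cap H}\preceq\mu_F$ and $\mu_{F\cup H}\preceq\mu_F$. Apply Lemma 2.1 to $F\cap H$ and $F\cup H$ at each point of $P$. ∎

**Lemma 2.3.** *Let $F$ be a minimizing set and $\psi\in C^2$. Suppose $\psi|_{\partial F}$ has a local maximum at $x$ and $\nabla\psi(x)\ne0$. Then, for one of the two choices $\nu=\pm\nabla\psi/|\nabla\psi|$,*
$$\operatorname{tr}\big(D^2_\nu\Phi(x,\nu)D^2\psi\big)\le|b(x,\nu)|\,|\nabla\psi|\quad\text{at }x.$$

*Proof.* A blow-up of $F$ at $x$ contains, or is contained in, a half-space whose boundary passes through the origin. By Lemma 2.1 and (I2), $\partial F$ is regular near $x$. At $x$ we have $\nabla\psi=s\nu$ for some $s\in\mathbb R$, and $D^2\psi\le sD\nu$ on the tangent space. Now use (2.2). ∎

## 3. The lift

### 3.1 Flattening the boundary

Write $x=(x_1,x_2,y)$ with $y\in\mathbb R^{n-2}$, and put
$$\rho=|(x_1,x_2)|,\qquad x'=(x_1,y),\qquad e=(1,0)\in\mathbb R\times\mathbb R^{n-2}.$$
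Take $p=0$, and write $\Gamma$ locally as $(x_1,x_2)=\gamma(y)$ with $\gamma(0)=0$ and $D\gamma(0)=0$. Let $\gamma_\rho$ be the mollification of $\gamma$ at scale $\rho$ by an even kernel, and set $\Psi(x)=x+(\gamma_\rho(y),0)$.

Then $\Psi$ is a $C^1$ diffeomorphism near $0$ with $D\Psi(0)=I$, and it maps $\{\rho=0\}$ to $\Gamma$. It is smooth for $\rho>0$, with
$$|D^k\Psi|\le C_k\rho^{1+\alpha-k}\qquad(k\ge2).$$

Pull $T$ back by $\Psi$. Inequality (1.1) is preserved, with a larger $K$, if we replace $\Phi$ by $\Phi(\Psi(x),\operatorname{cof}D\Psi(x)\nu)$ and $g$ by $(g\circ\Psi)\det D\Psi$. We keep the same letters for the new objects.

From now on $\Gamma=\{\rho=0\}$, and we work in a small ball $B_{r_0}$. The new data are continuous, and Section 2 applies to them away from $\Gamma$. For unit vectors $\nu$ we have $|b|\le C_0\rho^{\alpha-1}$, and the eigenvalues of $D^2_\nu\Phi$ on $\nu^\perp$ lie in $[\lambda^{-1},\lambda]$ for some $\lambda\ge1$.

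Put $\Phi_0=\Phi(0,\cdot)$. Dilation by $1/r$ replaces the data by $\Phi_r=\Phi(rx,\nu)$, $g_r=rg(rx)$ and $r^{n+1}K$. As $r\to0$, the pair $(\Phi_r,g_r)$ tends to $(\Phi_0,0)$ locally uniformly, and locally in $C^3\times C^1$ away from $\Gamma$. The same $C^3\times C^1$ convergence holds on $B_{1/2}$ if we dilate about points $p_i\to0$, $p_i\notin\Gamma$, by the factors $1/\rho(p_i)$.

### 3.2 Reduction to multiplicity one

Let $H_t$ be the open half-hyperplane bounded by $\Gamma$ with polar angle $t$. Orient it by the normal $(-\sin t,\cos t,0)$. After a reflection if necessary, $\partial[\![H_t]\!]=[\![\Gamma]\!]$. If $\partial T=Q[\![\Gamma]\!]$, then
$$T=Q[\![H_0]\!]-Df,\qquad f\in BV_{\rm loc}(B_{r_0};\mathbb Z).$$
Let $V$ be a ball disjoint from $\Gamma$, and let $\vartheta$ be a branch of the polar angle on $V$. Then $T=-Df_V$ in $V$, where $f_V=f-Q\lfloor\vartheta/2\pi\rfloor$.

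For $0\le i<Q$ define $T_i=[\![H_0]\!]-D\lfloor(f+i)/Q\rfloor$. Then $\sum_iT_i=T$ and $\partial T_i=[\![\Gamma]\!]$. In $V$ we have $T_i=-D\lfloor(f_V+i)/Q\rfloor$. Hence $T_i$ consists of the terms of (2.1) for $f_V$ whose indices lie in one residue class modulo $Q$. So $|T|=\sum_i|T_i|$, and each $T_i$ is a minimizer.

It therefore suffices to treat $Q=1$, as we do from now on.

### 3.3 Lifting to the universal cover

Let
$$X=\{(\rho,\theta,y):\rho>0,\ \theta\in\mathbb R,\ y\in\mathbb R^{n-2}\}$$
be the universal cover of $\mathbb R^n\setminus\Gamma$. We use the projection $x=(\rho\cos\theta,\rho\sin\theta,y)$ as a local coordinate. Let $X_r=\{|x|<r\}\subset X$, and let $\tau$ be the deck transformation $\theta\mapsto\theta+2\pi$.

The *lift* of $T=[\![H_0]\!]-Df$ is the set
$$E=\{\theta<2\pi f(x)\}\subset X_{r_0}.$$
Over a ball $V$ as above, the part of $E$ on the sheet $\theta=\vartheta+2\pi j$ projects to $\{f_V>j\}$. We normalize $E$ as in Section 2 and put $\Sigma=\partial E$. The lift has three properties.

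**(L1)** $E$ is locally a minimizing set. The current $T$ is the sum, without cancellation, of the projected boundaries of its sheets.

**(L2)** $E\subset\tau E$.

**(L3)** Over each compact subset of $B_{r_0}\setminus\Gamma$ we have $\{\theta<-N\}\subset E\subset\{\theta<N\}$ for some $N$.

The first two follow from (2.1) and the definition. For (L3), the lower density bound and (2.1) show that only finitely many of the sets $\partial\{f_V>j\}$ meet a given compact subset of $V$. Hence $f_V$ is locally bounded.

We may rotate coordinates about $\Gamma$ and shift $\theta$ by the same angle. This changes $f$ only by a constant and the indicator function of a wedge, and $E$ remains a lift.

Let $E_r$ and $\Sigma_r$ be the dilations of $E$ and $\Sigma$ by $1/r$. By Lemma 2.3, for small $r$ the set $\Sigma_r\cap X_3$ has the following property with $\delta=C_0r^\alpha$.

**(V$_\delta$)** Suppose the restriction of a $C^2$ function $\psi$ to the set has a local maximum at a point where $\nabla\psi\ne0$. Let $\Pi$ be the orthogonal projection onto $\nabla\psi^\perp$. Then there is a symmetric matrix $a$ with $\lambda^{-1}\Pi\le a\le\lambda\Pi$ such that, at that point,
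$$\operatorname{tr}(aD^2\psi)\le\delta\rho^{\alpha-1}|\nabla\psi|.$$

This property is invariant under the maps $\theta\mapsto\pm\theta+t$.

## 4. Two barriers

In this section $\Sigma$ denotes any relatively closed subset of $X_3$ satisfying (V$_\delta$), with $\delta>0$.

Put $w=(\lambda/\alpha)\rho^{1+\alpha}$. Then $D^2w\ge\lambda\rho^{\alpha-1}(e_1\otimes e_1+e_2\otimes e_2)$. Also $|\Pi e_1|^2+|\Pi e_2|^2\ge1$ for every orthogonal projection $\Pi$ onto a hyperplane. So every matrix $a$ as in (V$_\delta$) satisfies
$$\operatorname{tr}(aD^2w)\ge\rho^{\alpha-1}.\tag{4.1}$$

**Lemma 4.1 (bounded winding).** *There is $\varepsilon=\varepsilon(n,\lambda,\alpha)>0$ with the following property. If $\delta\le\varepsilon$ and $\theta$ is bounded on $\Sigma$ over each compact subset of $B_3\setminus\Gamma$, then $\theta$ is bounded on $\Sigma\cap X_{1/2}$.*

*Proof.* Let $m=2n\lambda+3$ and $x_0\in\Gamma\cap B_{1/2}$. Choose $\varepsilon\in(0,1)$, independent of $x_0$, so that for $|x-x_0|\le1$,
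$$\varepsilon mw\le\rho,\qquad\varepsilon\big|\nabla(mw-|x-x_0|^2)\big|\le\tfrac12.$$
Choose $k$ so that $\theta<k$ at all points of $\Sigma$ with $|x|\le2$ and $\rho\ge\varepsilon/2$. Let $s(t)=-\cos t$ for $0\le t\le\pi$ and $s(t)=1$ for $t\ge\pi$. On the set
$$Z=\Sigma\cap\{\theta\ge k,\ |x-x_0|\le1\}$$
consider the function
$$\psi=\rho\,s(\theta-k)+\varepsilon\big(mw-|x-x_0|^2\big).$$
We claim that $\psi\le0$ on $Z$.

Where $\theta=k$ we have $\psi\le0$. On all of $Z$ we have $\rho<\varepsilon/2$ and $\psi\le2\rho-\varepsilon|x-x_0|^2$. Hence $\psi<0$ where $|x-x_0|=1$. Moreover, for each $c>0$ the set $Z\cap\{\psi\ge c\}$ lies in $\{\rho\ge c/2\}$, so it is compact. If the claim fails, $\psi|_\Sigma$ therefore has a local maximum at a point $\xi\in Z$ with $\theta(\xi)>k$.

Near $\xi$, the function $\rho\,s(\theta-k)$ lies above a linear function of $x$ with unit gradient, with equality at $\xi$. Indeed, take $-\rho\cos(\theta-k)$ if $\theta(\xi)\le k+\pi$, and $\rho\cos(\theta-\theta(\xi))$ otherwise. Replace $\rho\,s(\theta-k)$ by this linear function, and call the resulting function $\tilde\psi$.

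Then $\tilde\psi|_\Sigma$ still has a local maximum at $\xi$, and $\frac12\le|\nabla\tilde\psi|\le\frac32$. By (4.1) and $\rho\le1$,
$$\operatorname{tr}(aD^2\tilde\psi)\ge\varepsilon(m\rho^{\alpha-1}-2n\lambda)\ge3\varepsilon\rho^{\alpha-1}.$$
This contradicts (V$_\delta$) and proves the claim.

Suppose now that a point $(\rho,\theta,y)\in\Sigma\cap X_{1/2}$ has $\theta\ge k+\pi$. The claim with $x_0=(0,0,y)$ gives $\rho\le\varepsilon\rho^2$, which is impossible. So $\theta$ is bounded above. The lower bound follows by replacing $\theta$ with $-\theta$. ∎

**Lemma 4.2 (Hopf estimate).** *For $0<\sigma\le\frac18$ there are $c,C>0$, depending only on $n,\lambda,\alpha,\sigma$, with the following property. Let $0\le h\le c$ and $\delta\le c$. Suppose that $\theta\le0$ on $\Sigma$, and that*
$$x_2\le-h\quad\text{on }\Sigma\cap\{\theta\ge-\pi/2,\ |x'-e|\le\sigma\}.$$
*Then $\theta\le-ch+C\delta$ on $\Sigma\cap X_{\sigma/2}$.*

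*Proof.* Fix $|y_0|<\sigma/2$ and put $z=(1,y_0)$. On the annulus $\sigma/2\le|x'-z|\le1$ let
$$\zeta(x')=\kappa\big(|x'-z|^{-N}-1\big),\qquad N=2n\lambda^2,$$
with $\kappa\in(0,1)$ so small that $\zeta\le\frac12$ and $|\nabla\zeta|\le1$. Then $\zeta\le1-|x'-z|\le x_1$.

Put $L=6\lambda/\alpha$ and define
$$Z=\Sigma\cap\{\theta\ge-\pi/2,\ x_2\ge-1,\ \sigma/2\le|x'-z|\le1\},$$
$$\psi=x_2+h\zeta+\delta(2w-Lx_1).$$
On $Z$ we have $x_1\ge0\ge x_2$ and $2w\le L(x_1-x_2)$. If $L\delta\le\frac12$, it follows that
$$\psi\le\tfrac12x_2+h\zeta\le h\rho\quad\text{on }Z.$$
So $\psi\le0$ on the parts of $Z$ where $|x'-z|=1$, where $|x'-z|=\sigma/2$, or where $x_2=-1$. Points of $Z$ with $\theta=-\pi/2$ have $|x'-z|=1$. Consequently, if $\psi$ has a positive supremum on $Z$, it is attained at a local maximum of $\psi|_\Sigma$.

At such a point $|\nabla\psi-e_2|\le C(h+\delta)\le\frac14$, provided $c$ is small. The unit vector $v=(x'-z)/|x'-z|$ is orthogonal to $e_2$, so $av\cdot v\ge1/(2\lambda)$. Therefore
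$$\operatorname{tr}(aD^2\zeta)\ge\kappa N|x'-z|^{-N-2}\Big(\frac{N+2}{2\lambda}-n\lambda\Big)>0.$$
With (4.1) this gives $\operatorname{tr}(aD^2\psi)\ge2\delta\rho^{\alpha-1}$, contradicting (V$_\delta$). Hence $\psi\le0$ on $Z$.

Now take a point of $\Sigma\cap X_{\sigma/2}$. We may assume that $\theta>-\pi/2$ there. Choose $y_0=y$. The point then lies in $Z$ and $\zeta\ge\kappa x_1$, so
$$\tan\theta=x_2/x_1\le-\kappa h+L\delta.$$
Since $\theta\le0$, this implies $\theta\le-\kappa h/2+L\delta$. ∎

## 5. The extreme angles

We return to the lift $E$ of $T$ and to $\Sigma=\partial E$. By (L3), $\Sigma$ meets every $X_r$. By Lemma 4.1, applied to a dilation of $\Sigma$, the numbers
$$\theta^+(r)=\sup_{\Sigma\cap X_r}\theta,\qquad\theta^-(r)=\inf_{\Sigma\cap X_r}\theta$$
are finite for small $r$. They are monotone in $r$, so they have finite limits $\theta^+\ge\theta^-$ as $r\to0$. By (L3) and connectedness,
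$$\{\theta<\theta^-(r)\}\subset E\subset\{\theta<\theta^+(r)\}\quad\text{in }X_r.\tag{5.1}$$
In particular $f$ is bounded near $0$.

**Lemma 5.1.** *Every sequence $r_i\to0$ has a subsequence along which $E_{r_i}$ converges locally in $X$, in the sense of (I1), to the lift $E_\infty$ of an autonomous $\Phi_0$-minimizer $T_\infty$ in $\mathbb R^n$ with boundary $[\![\Gamma]\!]$. For each choice of sign,*
$$E_\infty=\{\theta<\theta^\pm\}\quad\text{in a neighbourhood of }\{\theta=\theta^\pm\}\subset X.$$

*Proof.* The dilated currents are $T_r=[\![H_0]\!]-Df_r$, where the functions $f_r(x)=f(rx)$ are uniformly bounded on each ball for small $r$. Testing (1.1) with $\varphi=-f_r1_{B_R}$ bounds $|T_r|(B_R)$ independently of $r$. So, along a subsequence, $f_{r_i}\to f_\infty$ in $L^1_{\rm loc}$. Put $T_\infty=[\![H_0]\!]-Df_\infty$.

Let $\varphi\in BV(\mathbb R^n;\mathbb Z)$ have compact support. After passing to a further subsequence, choose a ball $B_R$ containing that support such that $\int_{\partial B_R}|f_{r_i}-f_\infty|\to0$ and none of the currents charges $\partial B_R$. Testing (1.1) for $T_{r_i}$ with $(f_\infty+\varphi-f_{r_i})1_{B_R}$ gives
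$$\mathbf\Phi_{r_i}(T_{r_i};B_R)\le\mathbf\Phi_{r_i}(T_\infty-D\varphi;B_R)+o(1).$$
By uniform convergence of the integrands and lower semicontinuity, $T_\infty$ is a $\Phi_0$-minimizer. The lifts converge in $L^1_{\rm loc}(X)$, and (I1) applies to them.

For the last assertion, rotate so that $\theta^+=0$. Then $E_\infty\subset\{\theta<0\}$ by (5.1). Suppose the point $\xi_0$ with $(\rho,\theta,y)=(1,0,0)$ is not in $\partial E_\infty$. Then a fixed ball around $\xi_0$ misses $\Sigma_{r_i}$ for large $i$.

Shift the angle on $\Sigma_{r_i}\cap X_3$ by $-\theta^+(3r_i)$, which tends to zero. Lemma 4.2 then applies with some fixed $\sigma,h>0$, and gives
$$\theta^+(\sigma r_i/2)\le\theta^+(3r_i)-ch+Cr_i^\alpha.$$
In the limit this reads $0\le-ch$, a contradiction.

Hence $\xi_0\in\partial E_\infty$. Lemma 2.1 and the connectedness of $\{\theta=0\}$ give the assertion for $\theta^+$. The argument for $\theta^-$ is the same after reversing the angle. ∎

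**Lemma 5.2.** *We have $\theta^+-\theta^-=2\pi q$ for an integer $q\ge0$.*

*Proof.* Suppose not. Then $H_{\theta^+}$ and $H_{\theta^-}$ are disjoint. Take $T_\infty$ as in Lemma 5.1. By that lemma and (L1),
$$[\![H_{\theta^+}]\!]+[\![H_{\theta^-}]\!]\preceq T_\infty.$$
So $R=T_\infty-[\![H_{\theta^+}]\!]$ is a minimizer without boundary in $\mathbb R^n$, and $[\![H_{\theta^-}]\!]\preceq R$.

Decompose $R$ as in (2.1). The decomposition is locally finite, so the boundary of one of the level sets contains a relatively open subset of $H_{\theta^-}$. By Lemma 2.2 that boundary contains the whole hyperplane, with constant normal. Therefore $-[\![H_{\theta^-+\pi}]\!]\preceq R$.

Since $R$ and $[\![H_{\theta^+}]\!]$ add without cancellation, we have $H_{\theta^-+\pi}\ne H_{\theta^+}$ and
$$[\![H_{\theta^+}]\!]-[\![H_{\theta^-+\pi}]\!]\preceq T_\infty.$$
The left-hand side is the boundary of a wedge, and this wedge is a minimizing set. Its opening is different from $\pi$, because $H_{\theta^+}\ne H_{\theta^-}$. This contradicts Lemma 2.1 at the origin. ∎

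## 6. The two extreme sheets touch

Rotate so that $\theta^+=0$ and $\theta^-=-2\pi q$. Define
$$E_1=E,\qquad E_2=\tau^qE,\qquad\Sigma_k=\partial E_k\quad(k=1,2),$$
$$\omega_1(r)=\theta^+(r),\qquad\omega_2(r)=-2\pi q-\theta^-(r),\qquad\omega=\omega_1+\omega_2.$$
The functions $\omega_k$ are nonnegative and nondecreasing, and they tend to $0$ as $r\to0$. By (L2) and (5.1),
$$E_1\subset E_2,\qquad E_1\subset\{\theta<\omega_1(r)\},\qquad E_2\supset\{\theta<-\omega_2(r)\}\quad\text{in }X_r.\tag{6.1}$$

Identify $\{|\theta|<\pi/2\}\subset X$ with $\{x_1>0\}\subset\mathbb R^n$. For small $x'$ with $x_1>0$, define
$$u_1(x')=\max\{x_2:|x_2|\le x_1,\ x\in\Sigma_1\},\qquad u_2(x')=\min\{x_2:|x_2|\le x_1,\ x\in\Sigma_2\}$$
whenever these sets are nonempty. Put $G=u_2-u_1$, and write $u_{k,r}(x')=u_k(rx')/r$ and $G_r=u_{2,r}-u_{1,r}$.

**Lemma 6.1.** *Let $D\Subset\{x_1>0\}\subset\mathbb R^{n-1}$. For small $r$, both functions $u_{k,r}$ are defined on $D$ and solve there the same equation (2.3), namely that of $(\Phi_r,g_r)$. Moreover $G_r\ge0$, and $u_{k,r}\to0$ in $C^2(D)$ as $r\to0$.*

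*Proof.* It suffices to prove this along a subsequence of any sequence $r_i\to0$. By Lemma 5.1 and (I2), in a fixed neighbourhood of $\overline D\times\{x_2=0\}$ the dilations of $E_1$ and $E_2$ are subgraphs of functions tending to zero in $C^{1,\gamma}$. These functions solve (2.3), so by Schauder estimates they tend to zero in $C^2$.

By (6.1), for large $i$ the dilation of $\Sigma_1$ has no points with $|\theta|\le\pi/4$ over $D$ above that neighbourhood. Likewise the dilation of $\Sigma_2$ has none below it. So the two functions are $u_{1,r}$ and $u_{2,r}$. They are ordered because $E_1\subset E_2$. ∎

**Lemma 6.2.** *There are $\beta,C>0$ such that $G(re)\le Cr^{1+\beta}$ for all small $r$.*

*Proof.* On the ball $|x'-e|<\frac12$ consider
$$p_1=x_1\tan\omega_1(3r)-u_{1,r},\qquad p_2=u_{2,r}+x_1\tan\omega_2(3r).$$
Both functions are nonnegative by (6.1), and both tend to zero as $r\to0$. The key identity is
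$$p_1(e)+p_2(e)=\tan\omega_1(3r)+\tan\omega_2(3r)+G_r(e)\ \ge\ \omega(3r)+G_r(e).\tag{6.2}$$

By (2.3), each $p_k$ satisfies $|A_k^{ij}\partial_{ij}p_k|\le Cr^\alpha$ with uniformly elliptic coefficients. Harnack's inequality [GT, Chapter 9] gives
$$h_k:=\tfrac12\min_{|x'-e|\le1/4}p_k\ \ge\ c\,p_k(e)-Cr^\alpha.$$

Let $\hat x$ denote the coordinates rotated by the angle $\omega_1(3r)$. In these coordinates the dilation of $\Sigma_1$ has angle at most $0$ in $X_3$. We check the remaining hypothesis of Lemma 4.2, with $\sigma=\frac18$ and $h=h_1$.

For small $r$, a point violating that hypothesis would satisfy $|x'-e|\le\frac14$ and $|\theta|\le\pi/4$. Hence $x_2\le u_{1,r}(x')$ at that point, and so
$$\hat x_2=\cos\omega_1(3r)\,\big(x_2-x_1\tan\omega_1(3r)\big)\le-\tfrac12p_1(x')\le-h_1.$$
Thus there is no such point.

We apply Lemma 4.2 to the dilation of $\Sigma_1$, and in the same way to that of $\Sigma_2$ with the angle reversed. This gives, for some $c\in(0,1)$,
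$$\omega_k(r/16)\le\omega_k(3r)-c\,p_k(e)+Cr^\alpha\qquad(k=1,2).$$
Add these two inequalities and use (6.2):
$$\omega(r/16)+c\,G_r(e)\le(1-c)\,\omega(3r)+Cr^\alpha.\tag{6.3}$$

Both terms on the left are nonnegative. Dropping the second and iterating [GT, Lemma 8.23] gives $\omega(r)\le Cr^\beta$ for some $\beta\in(0,\alpha)$. Dropping the first then gives $G_r(e)\le Cr^\beta$, which is the assertion. ∎

**Lemma 6.3.** *The set $\Sigma_1\cap\Sigma_2$ meets $X_r$ for every $r>0$.*

*Proof.* Otherwise $G(re)>0$ for all small $r$. Subtracting the equations of $u_{1,r}$ and $u_{2,r}$ gives
$$A_r^{ij}\partial_{ij}G_r+B_r^i\partial_iG_r+C_rG_r=0.$$
By Lemma 6.1 and the $C^3\times C^1$ convergence of the data, $B_r$ and $C_r$ tend to zero locally uniformly in $\{x_1>0\}$. Likewise $A_r$ tends to a constant positive definite matrix $A_0$.

By Harnack's inequality and interior estimates, every sequence $r_i\to0$ has a subsequence along which $G_r/G_r(e)$ converges locally uniformly. The limit $G_\infty$ is a nonnegative solution of $A_0^{ij}\partial_{ij}G_\infty=0$ in $\{x_1>0\}$ with $G_\infty(e)=1$. Harnack's inequality and the usual Hopf barrier in the ball $|x'-e|<1$ give
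$$G_\infty(te)\ge c_0t\qquad(0<t<1),$$
where $c_0>0$ depends only on $n$ and $A_0$.

Fix $t\in(0,1)$ with $t^{\beta/2}<c_0$. It follows that
$$G(tre)\ge t^{1+\beta/2}G(re)\quad\text{for all small }r.$$
Iterating from one such $r$ gives $G(t^jre)\ge t^{j(1+\beta/2)}G(re)$ for all $j$. For large $j$ this contradicts Lemma 6.2. ∎

## 7. Proof of Theorem 1

Put $\Sigma_*=\Sigma_1\cap\Sigma_2$. By (6.1),
$$|\theta|\le\omega(r)\quad\text{on }\Sigma_*\cap X_r.\tag{7.1}$$

**Step 1: local structure of $\Sigma_*$.** We claim that there is $\eta>0$ with the following property. For every $\xi\in\Sigma_*\cap X_\eta$, in the cylinder
$$C_\xi=\{|x'-x'(\xi)|<\eta\rho(\xi),\ |x_2-x_2(\xi)|<\eta\rho(\xi)\}$$
around $\xi$, both $E_1$ and $E_2$ equal the subgraph of one and the same $C^2$ function, whose gradient is at most $\frac12$.

Suppose the claim fails for $\eta=1/i$ at points $\xi_i$. Dilate about $\xi_i$ by $1/\rho(\xi_i)$. By Section 3.1 and (I1), along a subsequence the dilations of $E_1$ and $E_2$ converge in $B_{1/2}$ to autonomous minimizing sets. Both limits have $0$ on their boundary. By (6.1) and (7.1), the first limit is contained in $\{x_2<0\}$ and the second contains $\{x_2<0\}$.

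By Lemma 2.1, both limits equal $\{x_2<0\}$ near $0$. By (I2), in a fixed cylinder both dilated sets are subgraphs of solutions of (2.3), with gradients tending to zero. These solutions are ordered and touch at $0$, so they coincide. This contradicts the choice of $\xi_i$ and proves the claim.

**Step 2: $\Sigma_*$ is a graph over a half-disc.** Choose $s<\eta/2$ so small that $\bar\omega:=\omega(2s)$ satisfies $\bar\omega<\pi/4$ and $2\tan\bar\omega<\eta$. Put
$$\mathcal C=\{|x'|<s,\ |x_2|<s\}\subset\mathbb R^n,\qquad D^+=\{|x'|<s,\ x_1>0\},$$
$$\mathcal W=\{x'\in D^+,\ |\theta|\le\bar\omega\}\subset X.$$
By (7.1), the part of $\Sigma_*$ over $\mathcal C$ lies in $\mathcal W$. For $\xi\in\Sigma_*\cap\mathcal W$, the whole vertical segment of $\mathcal W$ through $\xi$ lies in $C_\xi$.

Hence the projection $\Sigma_*\cap\mathcal W\to D^+$ is injective and has open image. The image is closed in $D^+$ because $\Sigma_*$ is closed. It is nonempty by Lemma 6.3. So it is all of $D^+$.

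Thus $\Sigma_*\cap\mathcal W$ is the graph $M$ of a function $v\in C^2(D^+)$ with $|Dv|\le\frac12$ and $|v|\le x_1$. In particular $v$ extends to a Lipschitz function vanishing on $\{x_1=0\}$. With the upward orientation, $\partial[\![M]\!]=[\![\Gamma]\!]$ in $\mathcal C$.

**Step 3: splitting off $M$.** The $q+1$ sets $\tau^jE$, $0\le j\le q$, lie between $E_1$ and $E_2$. So they all coincide near $M$, and (L1) gives
$$(q+1)[\![M]\!]\preceq T\quad\text{in }\mathcal C.\tag{7.2}$$

Write $[\![M]\!]=[\![H_0]\!]-Df_M$ in $\mathcal C$. Choose the additive integer constant in $f_M$ so that the lift $E_M=\{\theta<2\pi f_M\}$ has boundary $\Sigma_*\cap\mathcal W$. Over $\mathcal C$ we compare the lifts in three regions.

* In $\mathcal W$ we have $E_1=E_M=E_2$.
* The region $\theta>\bar\omega$ misses both $E_1$ and $E_M$.
* The region $\theta<-\bar\omega$ is contained in both $E_M$ and $E_2$.

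Therefore $E\subset E_M\subset\tau^qE$, which means that $-q\le f-f_M\le0$. By (2.1),
$$T-[\![M]\!]=-D(f-f_M)=\sum_{j=1}^q\mu_{F_j},\qquad F_j=\{f-f_M>-j\}.\tag{7.3}$$
The sets $F_j$ are nested. By (7.2) they are minimizing sets in all of $\mathcal C$. Again by (7.2), the sum in (7.3) has multiplicity at least $q$ on $M$. It has only $q$ terms, so $M\subset\partial F_j$ for every $j$.

We now return to the original coordinates, in which $\Phi$ is $C^3$ across $\Gamma$. Since $D\Psi(0)=I$, this does not change blow-ups at the origin.

**Step 4: the case $q\ge1$.** By (7.1), the dilations of $M$ converge to $H_0$. So any blow-up of $F_j$ at $0$ is an autonomous minimizing set in $\mathbb R^n$ whose boundary contains $H_0$. By Lemma 2.2 it is a half-space near $0$. By (I2), $\partial F_j$ is a $C^2$ solution of (2.2) near $0$.

These $q$ hypersurfaces bound nested sets and all pass through $0$. By the strong maximum principle they coincide near $0$ with a single hypersurface $S$, which contains $\overline M$. Now (7.3) reads $T=[\![M]\!]+q[\![S]\!]$. Here $M$ is one side of the $C^{1,\alpha}$ hypersurface $\Gamma$ of $S$, as required.

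**Step 5: the case $q=0$.** Here (7.3) reads $T=[\![M]\!]$. Near $0$, the surface $M$ is the graph of a Lipschitz function over a $C^{1,\alpha}$ domain, with $C^{1,\alpha}$ boundary values. This function is a weak solution of the Euler–Lagrange equation. That equation is quasilinear and in divergence form, with $C^1$ coefficients, and it is uniformly elliptic on bounded gradients.

Such a solution is $C^{1,\gamma}$ up to the boundary for some $\gamma>0$ [GG, L]. Equation (2.3) is then a linear equation with Hölder continuous coefficients and right-hand side. The intermediate Schauder estimates [GH] give regularity of class $C^{1,\alpha}$ up to the boundary.

Together with Section 3.2, this proves Theorem 1. ∎

## 8. Proofs of the corollaries

*Proof of Corollary 2.* A minimizer of finite mass exists by the Federer–Fleming compactness theorem and lower semicontinuity. Any such minimizer has compact support, by the lower density bound. Part 1 follows from Theorem 1 and (I3).

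For part 2, let $\bar x$ maximize $|x|^2$ on $\operatorname{spt}T$. Suppose that $\bar x\notin\Gamma$, or that $\bar x$ is two-sided. Then, near $\bar x$, the support of $T$ contains the boundary of a minimizing set passing through $\bar x$. Lemma 2.3 with $\psi=|x|^2$ and $b=0$ gives $\operatorname{tr}D^2_\nu\Phi\le0$, which is false. So $\bar x$ is a one-sided point of $\Gamma$. By Theorem 1 the integer $q$ is locally constant on $\Gamma$, so it vanishes identically.

For part 3, parts 1 and 2 show that $\operatorname{spt}T$ is a compact embedded surface with boundary $\Gamma$. The same maximum principle excludes closed components, so the surface is connected. By the constancy theorem, $T$ orients it with constant multiplicity. This multiplicity is one near $\Gamma$. ∎

*Proof of Corollary 3.* Fix $p\in\Gamma$. Choose a smooth vector field $Y$, supported in a closed ball in $U\setminus\Gamma$, with $\int Y\cdot dT\ne0$. Its flow produces currents $T-D\varphi_t$. The volume change $\int\varphi_t$ and the change in total energy are $C^2$ functions of $t$, and the first has nonzero derivative at $0$. So there are $v_0>0$ and $\kappa\in\mathbb R$ such that any volume change $v$ with $|v|\le v_0$ can be produced at energy cost $\kappa v+O(v^2)$.

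Let $U'\Subset U$ be a ball around $p$ disjoint from the ball supporting $Y$, and let $\varphi$ have compact support in $U'$. If $|\int\varphi|\le v_0$, correct the volume using the flow. This yields (1.1) with $g-\kappa$ in place of $g$, for some $K$. If $|\int\varphi|>v_0$, the same inequality holds after enlarging $K$, because $\mathbf\Phi(T;U')$ is finite. Hence Theorem 1 applies in $U'$. ∎
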